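\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}

\title[John condition for nonlocal minimal surfaces]{On the John condition and Sobolev--Poincar\'e inequalities for nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that minimizers of the fractional $s$-perimeter in $\R^n$, and smooth stable sets, satisfy a local John condition whose constant depends only on $n$ and $s$. The regular part of their boundary satisfies such a condition as well. It follows that the classical isoperimetric inequality holds on these surfaces in every dimension $n\ge3$, with no curvature term, and that the Bombieri--Giusti inequality holds on a bounded number of pieces. We also obtain improved fractional Sobolev--Poincar\'e inequalities, both in the set and on its boundary. A counterexample shows that stability cannot be omitted.
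\end{abstract}

\maketitle

\section{Introduction}

Sets of least perimeter are connected in a strong quantitative sense. Suppose that $E$ minimizes the perimeter in a ball $B(x_0,R)\subset\R^n$, where $n\ge3$ and $x_0\in\partial E$. Bombieri and Giusti \cite{BG} proved that there are constants $\varepsilon,C>0$, depending only on $n$, such that
\begin{equation}\label{e.BG}
\inf_{a\in\R}\biggl(\int_{\partial E\cap B(x_0,\varepsilon R)}|u-a|^{\frac{n-1}{n-2}}\,d\cH^{n-1}\biggr)^{\frac{n-2}{n-1}}
\le C\int_{\partial E\cap B(x_0,R)}|\nabla u|\,d\cH^{n-1}
\end{equation}
for smooth $u$, where $\nabla$ is the tangential gradient. The corresponding inequality for compactly supported functions is the isoperimetric inequality
\begin{equation}\label{e.iso}
\cH^{n-1}(A)^{\frac{n-2}{n-1}}\le C\,\cH^{n-2}(\partial A)\,,
\end{equation}
which is valid on every minimal hypersurface by the work of Allard \cite{Al} and of Michael and Simon \cite{MS}. As for the two sides of the surface, David and Semmes \cite{DS} showed that quasiminimal surfaces of codimension one bound John domains.

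We study these questions for the nonlocal minimal surfaces of Caffarelli, Roquejoffre and Savin \cite{CRS}, in which the perimeter is replaced by the $W^{s,1}$-seminorm of $\chi_E$, $0<s<1$. Minimizers can be singular: this happens in $\R^8$ for every $s$ by \cite{dPW}, and in $\R^7$ for small $s$ by \cite{Pa}. Near singular points there are good estimates of size. Both $E$ and its complement are Ahlfors $n$-regular \cite{CRS}, and $\partial E$ is Ahlfors $(n-1)$-regular by the perimeter bound of Cinti, Serra and Valdinoci \cite{CSV}. Such estimates suffice for fractional Sobolev inequalities in which all pairs of points interact. We refer to Zhou \cite{Z} for domains, and to Cabr\'e and Cozzi \cite{CC} and Thompson \cite{Th} for nonlocal minimal surfaces.

Estimates of size do not give \eqref{e.BG} or \eqref{e.iso}. Nor do they give the improved fractional Sobolev--Poincar\'e inequality
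\begin{equation}\label{e.improved}
\int_G|u-u_G|^{q}\,dx\le C\biggl(\int_G\int_{B(x,\tau\dist(x,\partial G))}\frac{|u(x)-u(y)|^p}{|x-y|^{n+\delta p}}\,dy\,dx\biggr)^{q/p},
\end{equation}
where $q=np/(n-\delta p)$. Inequality \eqref{e.improved} holds in John domains, by Hurri-Syrj\"anen and V\"ah\"akangas \cite{HV} for $p>1$ and by Dyda, Ihnatsyeva and V\"ah\"akangas \cite{DIV} for $p=1$. The latter paper shows that Ahlfors regularity is not enough for \eqref{e.improved}. It also shows, following Buckley and Koskela \cite{BK}, that the John condition is necessary under a separation property.

Our main result, Theorem \ref{t.john}, supplies the missing connectivity. Let $E$ be a minimizer of the $s$-perimeter, or a smooth stable set, in $B(x_0,10R)$. Then every point of $E\cap B(x_0,R)$ is joined by a John curve in $E$ to one of at most $C(n,s)$ centers. The same is true within the regular part of $\partial E$, when the distance to the boundary is replaced by the regularity scale. There is no restriction on $n\ge3$ or on $s\in(0,1)$.

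In \S\ref{s.sobolev} we deduce that \eqref{e.iso} holds on these surfaces, although their classical mean curvature need not vanish; see Corollary \ref{c.iso}. More precisely, \eqref{e.BG} and the improved fractional inequalities, in $E$ and on $\partial E$, hold on each of a bounded number of pieces; see Theorem \ref{t.sp}. In \S\ref{s.compare} we show that the full fractional seminorms are controlled by the truncated ones for a range of exponents. This may fail in a general John domain \cite[\S3]{DIV}. To our knowledge, neither the John condition nor inequality \eqref{e.iso} has appeared in the literature for nonlocal minimal surfaces in general dimension.

The classical proofs use the additivity of the perimeter, which allows one to discard a part of $E$ that is poorly attached to the rest. The $s$-perimeter is not additive, and separate parts of $E$ attract each other. In \S\ref{s.counter} we show that a stationary nonlocal minimal surface can contain an arbitrarily small sphere. Thus, in contrast with the classical case, \eqref{e.iso} is false without stability.

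Instead of discarding a sheet of the surface, we translate it. The kernel $|z|^{-n-s}$ is strictly subharmonic away from the origin. Hence, as in Earnshaw's theorem in electrostatics, the other sheets cannot hold a compact sheet in stable equilibrium. Translations with a cutoff, applied to the whole set, were used by Savin and Valdinoci \cite{SV} and in \cite{CSV}. In \S\ref{s.sheets} we apply them to a single sheet, which may be unbounded and singular, and we obtain a Hardy type inequality that prevents the sheet from being thin. A blow-up argument in the spirit of \cite{BG} then gives the John condition in \S\ref{s.john}.

\section{Notation and preliminaries}

Throughout, $n\ge3$, $0<s<1$ and $K(z)=|z|^{-n-s}$. Unless stated otherwise, $C$ denotes a constant that depends only on $n$ and $s$. We write $B_r=B(0,r)$, and $u_A$ is the mean value of $u$ over $A$. For a measurable set $E$ and a bounded open set $U$, let
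\[
P_s(E,U)=\iint_{(E\times E^c)\setminus(U^c\times U^c)}K(x-y)\,dx\,dy\,.
\]
Sets are modified on a null set so that $\partial E$ consists of the points $x$ with $0<|E\cap B(x,r)|<|B(x,r)|$ for all $r>0$.

\begin{defn}
Let $\Omega$ be open and let $P_s(E,U)<\infty$ for all $U\Subset\Omega$. The set $E$ is a minimizer in $\Omega$ if $P_s(E,U)\le P_s(F,U)$ whenever $U\Subset\Omega$ and $F\setminus U=E\setminus U$. It is stationary in $\Omega$ if, for all $U\Subset\Omega$ and $Y\in C_c^\infty(U;\R^n)$, the function $t\mapsto P_s((\mathrm{id}+tY)(E),U)$ has zero derivative at $t=0$. It is stable if, in addition, the second derivative at $t=0$ is nonnegative.

We write $E\in\cS(\Omega)$ if $E$ is a minimizer in $\Omega$, or if $E$ is stable in $\Omega$ and $\partial E\cap\Omega$ is a smooth hypersurface.
\end{defn}

Minimizers are stable, and the class $\cS$ is invariant under similarities and complementation. By \eqref{e.density} below, $|\partial E\cap\Omega|=0$, so we take $E\cap\Omega$ to be open. We write $d(x)=\dist(x,\partial E)$.

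\begin{defn}
A Lipschitz half-space is the image under a rigid motion of a set $\{y_n<h(y')\}$, where $h:\R^{n-1}\to\R$ is $1$-Lipschitz. The regularity scale $\rho(x)$ at $x\in\Omega$ is the supremum of all $r>0$ such that $B(x,r)\subset\Omega$ and $E$ coincides in $B(x,r)$ with a Lipschitz half-space. We put $\rho(x)=0$ if there is no such $r$. The regular part of the boundary is
\[
\Sigma=\{x\in\partial E\cap\Omega:\rho(x)>0\}\,.
\]
\end{defn}

For $E\in\cS(\Omega)$ the set $\Sigma$ is a smooth hypersurface, see \cite{FV}. The function $\rho$ is $1$-Lipschitz, and $\rho\ge\min\{d,\dist(\cdot,\partial\Omega)\}$.

Let $x\in\Sigma$ and $r<\rho(x)$, and use graph coordinates centered at $x$. The graph over the disc $\{|y'|<r/2\}$ lies in $B(x,r)$ and contains $\partial E\cap B(x,r/2)$. Considering this graph and the region $\{|y'|<r/2,\ -3r/4<y_n<h(y')\}$, we obtain two elementary facts.
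\begin{itemize}
\item[(L1)] Any $y,z\in\partial E\cap B(x,r/2)$ are joined in $\Sigma\cap B(x,r)$ by an arc of length at most $2|y-z|$.
\item[(L2)] The set $E\cap B(x,r/2)$ lies in one component of $E\cap\Omega$, and this component contains a ball of radius $r/3$.
\end{itemize}

The next theorem collects the known results that we use. We write $D\chi_E=-\nu\,\sigma$, where $\sigma$ is the perimeter measure and $\nu$ is the outer unit normal.

\begin{thm}\label{t.known}
There are $c_0,\varepsilon_0,C>0$, depending only on $n$ and $s$, such that the following statements hold for $E\in\cS(\Omega)$.
\begin{itemize}
\item[(A)] If $B=B(x,r)$ and $B(x,2r)\subset\Omega$, then
\begin{align}
\min\{|E\cap B|,|B\setminus E|\}&\ge c_0|B|\quad\text{if }x\in\partial E\,,\label{e.density}\\
\sigma(B)&\le Cr^{n-1}\,.\label{e.growth}
\end{align}
\item[(B)] If $x\in\partial E$, $B(x,2r)\subset\Omega$, and $\partial E\cap B(x,r)$ lies within distance $\varepsilon_0r$ of a hyperplane through $x$, then $\rho(x)\ge\varepsilon_0r$.
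\item[(C)] An $L^1_{\rm loc}(\R^n)$-limit of minimizers in $B_j$, $j\to\infty$, is a minimizer in $\R^n$. The boundary of a minimizer is a $C^1$ hypersurface outside a closed set of Hausdorff dimension at most $n-3$.
\item[(D)] If $\partial E\cap\Omega$ is smooth, $B(x,4r)\subset\Omega$, $\Sigma'=\Sigma\cap B(x,3r)$ and $f\in C_c^\infty(B(x,2r))$, then
\begin{multline*}
\iint_{\Sigma'\times\Sigma'}f(y)^2|\nu(y)-\nu(z)|^2K(y-z)\,d\sigma\,d\sigma\\
\le\iint_{\Sigma'\times\Sigma'}|f(y)-f(z)|^2K(y-z)\,d\sigma\,d\sigma+\frac{C}{r^{1+s}}\int f^2\,d\sigma\,.
\end{multline*}
\end{itemize}
\end{thm}

Inequality \eqref{e.density} is \cite[Theorem 4.1]{CRS} for minimizers; for smooth solutions of the nonlocal minimal surface equation it follows from \cite{KT}. Inequality \eqref{e.growth} is \cite[Theorem 1.1]{CSV}; see \cite{CCS} for the equivalence of the notions of stability for smooth sets. Statement (B) is the improvement of flatness theorem of \cite[\S6]{CRS}, which holds for viscosity solutions, see \cite[Theorem 1.10]{Moy}. For (C) we refer to \cite[Theorem 3.3]{CRS} and \cite{SV}. Statement (D) is the second variation formula of \cite{DPW,F2M3}, in which the interaction with the complement of $B(x,3r)$ is estimated by the last term; see also \cite{CDSV}.

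\begin{rem}\label{r.compact}
Let $E_j\in\cS(\Omega_j)$ with $\Omega_j\supset B_j$. By \eqref{e.growth}, a subsequence converges in $L^1_{\rm loc}(\R^n)$ to a set $F$. By \eqref{e.density}, the boundaries converge locally in the Hausdorff sense. Hence $F$ satisfies \eqref{e.density} and \eqref{e.growth} in $\R^n$, and we may take $F$ to be open.
\end{rem}

We need to know that the set where $\rho$ is small has codimension strictly larger than $2+s$, uniformly at all scales. The proof uses a standard covering iteration and a self-improvement argument of the kind found in \cite{KZ}.

\begin{prop}\label{p.scale}
There is $\beta=\beta(n,s)\in(2+s,3)$ such that
\begin{equation}\label{e.scale}
\int_{B(x,r)}\rho^{-\beta}\,dy\le Cr^{n-\beta}
\end{equation}
whenever $E\in\cS(\Omega)$ and $B(x,2r)\subset\Omega$.
\end{prop}

\begin{proof}
By covering $B(x,r)$ with smaller balls, we may assume that $B(x,\Lambda r)\subset\Omega$ for a large constant $\Lambda=\Lambda(n,s)$. By H\"older's inequality it suffices to find some exponent $\beta>2+s$ in each of the following two cases.

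\emph{Minimizers.} Fix $\alpha\in(n-3,n-2-s)$. We claim that there is $\varepsilon\in(0,1/4)$ with the following property: if $B(x,r/\varepsilon)\subset\Omega$, then $\{\rho\le\varepsilon r\}\cap\overline B(x,r)$ is covered by finitely many balls $B(x_i,r_i)$ with
\[
x_i\in\overline B(x,r)\,,\qquad\varepsilon r\le r_i\le r/4\,,\qquad\sum_ir_i^\alpha\le r^\alpha\,.
\]
Otherwise there are counterexamples $E_j$ with $x=0$, $r=1$ and $\varepsilon=1/j$ that converge to a minimizer $F$. By (C), the singular points of $\partial F$ in $\overline B_1$ are covered by finitely many open balls, centered in $\overline B_1$, with $r_i\le1/4$ and $\sum r_i^\alpha\le1$. At every other point of $\overline B_1$ we have $\liminf\rho_j>0$, by Remark \ref{r.compact} and (B). Since the functions $\rho_j$ are $1$-Lipschitz, these balls serve for $E_j$ when $j$ is large. This contradiction proves the claim.

Let $0<t<\varepsilon r$. We apply the claim repeatedly to every ball whose radius exceeds $t/\varepsilon$; observe that $B(x_i,r_i/\varepsilon)\subset B(x,r/\varepsilon)$. The result is a cover of $\{\rho\le t\}\cap B(x,r)$ by balls with radii in $[t,t/\varepsilon]$ and $\sum r_i^\alpha\le r^\alpha$. Thus $|\{\rho\le t\}\cap B(x,r)|\le Ct^{n-\alpha}r^\alpha$, which gives \eqref{e.scale} for $2+s<\beta<n-\alpha$.

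\emph{Smooth stable sets.} We claim that there is $\varepsilon\in(0,1)$ such that, if $w\in\Sigma$, $B(w,2t)\subset\Omega$ and $\rho(w)\le\varepsilon t$, then
\begin{equation}\label{e.excess}
\iint_{\{y,z\in B(w,t)\,:\,|y-z|\ge\varepsilon t\}}|\nu(y)-\nu(z)|^2\,d\sigma\,d\sigma\ge\varepsilon t^{2n-2}\,.
\end{equation}
Otherwise there are counterexamples $E_j$ with $w=0$, $t=1$ and $\varepsilon=1/j$. By \eqref{e.growth}, the integral over all of $B_1\times B_1$ tends to zero. By \eqref{e.density} and the relative isoperimetric inequality, $\sigma_j(B_1)\ge1/C$. Hence, along a subsequence, $\int_{B_1}|\nu_j-e|^2\,d\sigma_j\to0$ for a unit vector $e$. Any $L^1(B_1)$-limit of $\chi_{E_j}$ is therefore a nonincreasing function of $y\cdot e$. By \eqref{e.density} it is the characteristic function of $\{y\cdot e<0\}$, and $\partial E_j\cap B_{1/2}$ approaches the hyperplane $e^\perp$ uniformly. Now (B) contradicts $\rho_j(0)\to0$, and the claim follows.

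Let $0<t\le r$. Each point of $\{\rho\le\varepsilon t/2\}\cap B(x,r)$ lies within distance $\varepsilon t/2$ of a point $w\in\Sigma$ to which \eqref{e.excess} applies. By Fubini's theorem,
\[
|\{\rho\le\varepsilon t/2\}\cap B(x,r)|\le Ct^{2+s}\iint_{\substack{y,z\in B(x,5r)\\ \varepsilon t\le|y-z|\le2t}}|\nu(y)-\nu(z)|^2K(y-z)\,d\sigma\,d\sigma\,.
\]
By (D) and \eqref{e.growth}, the last integrand has integral at most $Cr^{n-2-s}$ over $B(x,5r)\times B(x,5r)$. We multiply by $t^{-3-s}$ and integrate over $(0,r)$ to obtain \eqref{e.scale} with the exponent $2+s$.

On $B(x,r)$ we have either $\rho\le3r$, or $\sup\rho\le3\inf\rho$. In both cases the mean value of $\rho^{-2-s}$ over the ball is at most $C$ times its infimum. Thus $\rho^{-2-s}$ is locally an $A_1$ weight, and the reverse H\"older inequality gives \eqref{e.scale} for some $\beta>2+s$.
\end{proof}

Suppose that $0<t\le r$ and $B(x,4r)\subset\Omega$. By taking a maximal $t$-separated subset, we see from \eqref{e.scale} that
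\begin{equation}\label{e.cover}
\{\rho\le t\}\cap B(x,r)\ \text{ is covered by $C(r/t)^{n-\beta}$ balls of radius $t$}\,.
\end{equation}
Hence, by \eqref{e.growth},
\begin{equation}\label{e.smallarea}
\sigma(\{\rho\le t\}\cap B(x,r))\le C(t/r)^{\beta-1}r^{n-1}\,.
\end{equation}
In particular, $\sigma$ is the restriction of $\cH^{n-1}$ to $\Sigma$. We also need the following elementary estimate.

\begin{lem}\label{l.BV}
Suppose that $|D\chi_W|(B(x,r))\le\theta r^{n-1}$ for all $r\ge R$. Then
\[
\int_{B(x,R)}\int_{\R^n}|\chi_W(y)-\chi_W(z)|K(y-z)\,dz\,dy\le C\theta R^{n-s}\,.
\]
\end{lem}

\begin{proof}
The pairs with $|y-z|<R$ are handled by the inequality
\begin{equation}\label{e.translate}
\int_{B(x,R)}|\chi_W(y+h)-\chi_W(y)|\,dy\le|h|\,|D\chi_W|(B(x,2R))\,,\qquad|h|<R\,.
\end{equation}
By the Poincar\'e inequality, the mean oscillation of $\chi_W$ on $B(x,2^kR)$ is at most $C\theta$ for every $k\ge0$. So the mean value of $|\chi_W(y)-\chi_W(z)|$ over $B(x,R)\times B(x,2^kR)$ is at most $C(k+1)\theta$. The remaining pairs therefore contribute at most $C\theta R^{n-s}\sum_{k\ge0}(k+1)2^{-ks}$.
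\end{proof}

\section{Counterexamples}\label{s.counter}

We first show that the results of this paper do not follow from the nonlocal minimal surface equation alone.

\begin{prop}\label{p.counter}
For every $a\in(0,1)$ there is a set $E$, stationary in $B_1$, whose boundary is a finite union of spheres centered at the origin, one of which has radius less than $a$.
\end{prop}

The smallest sphere has empty relative boundary, so it violates \eqref{e.iso}. After passing to the complement if necessary, the ball inside it is a component of $E$. Letting $a\to0$, we see that Theorems \ref{t.john} and \ref{t.sp} fail for smooth stationary sets.

\begin{proof}[Proof of Proposition \ref{p.counter}]
Write $P(E)=\int_E\int_{E^c}K(x-y)\,dy\,dx$. Then $|P(E)-P(F)|\le P(E\triangle F)$. By \eqref{e.translate}, a spherical shell $T\subset B_1$ of thickness $h$ satisfies $P(T)\le Ch^{1-s}$.

For $(r_1,\dots,r_k)\in[0,1]^k$, consider the set of points $x$ such that $|x|<r_i$ for an odd number of indices $i$. By continuity, $P$ attains its maximum over this family at some set $E_k$. Every sphere of $\partial E_k\cap B_1$ can be moved in both directions within the family, so the first variation in the radial direction is zero. The nonlocal mean curvature is constant on each sphere by symmetry. Hence it vanishes, and $E_k$ is stationary in $B_1$.

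Suppose that $\partial E_k\cap B_a=\emptyset$ for all $k$. Since $P(B_b)=b^{n-s}P(B_1)$, we can fix $b\in(0,a/2)$ such that
\[
\gamma:=P(B_b)-2\int_{B_b}\int_{B_a^c}K(x-y)\,dy\,dx>0\,.
\]
If $\partial E_k$ has fewer than $k$ spheres, let $F_k=E_k$. Otherwise two of the radii differ by at most $1/(k-1)$, and we obtain $F_k$ by deleting both. In each case $\chi_{F_k}$ is constant on $B_a$, the set $F_k\triangle B_b$ belongs to the family, and
\[
P(F_k\triangle B_b)\ge P(F_k)+\gamma\ge P(E_k)-Ck^{s-1}+\gamma\,.
\]
For large $k$ this contradicts the maximality of $E_k$.
\end{proof}

\begin{rem}
Known examples explain the form of our results. For $s$ close to $1$, a periodic union of slabs of width comparable to $\sqrt{1-s}$ is stable in the unit ball \cite[Remark 1.2]{CDSV}. Thus the John constant and the number of pieces must depend on $s$. Moreover, for small $s$ there is a stable cone $\{|x_7|>\alpha|x'|\}$ in $\R^7$, see \cite{DPW}. It has two components, so stability does not force connectedness even in the whole space.
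\end{rem}

\section{From stability to connectivity}\label{s.sheets}

For $\eta\in C_c^\infty(\R^n)$ we write
\[
Q_E(\eta)=-\int_E\int_{E^c}\nabla_x\cdot\nabla_y\bigl[(\eta(x)-\eta(y))^2K(x-y)\bigr]\,dy\,dx\,.
\]
The integrand is bounded by $C(n,s,\eta)K(x-y)$, and it vanishes unless $x$ or $y$ belongs to $\supp\eta$. The following theorem is the core of the paper. It will be applied to blow-up limits.

\begin{thm}\label{t.sheets}
Let $F\subset\R^n$ be an open set that satisfies \eqref{e.density} and \eqref{e.growth} with $\Omega=\R^n$. Let $\varrho:\R^n\to[0,\infty)$ be a $1$-Lipschitz function that satisfies \eqref{e.scale} for all balls, and suppose that $F$ coincides with a Lipschitz half-space in $B(x,r)$ whenever $r<\varrho(x)$. Assume that $Q_F(\eta)\ge0$ for all $\eta\in C_c^\infty(\R^n)$. Then the following hold.
\begin{itemize}
\item[(A)] The function $\varrho$ is unbounded on every component of $\partial F\cap\{\varrho>0\}$.
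\item[(B)] Every component of $F$ contains arbitrarily large balls.
\end{itemize}
\end{thm}

The assumption on $Q_F$ comes from the next lemma.

\begin{lem}\label{l.Q}
If $E$ is stable in $\Omega$, then $Q_E(\eta)\ge0$ for all $\eta\in C_c^\infty(\Omega)$. If $F$ satisfies \eqref{e.growth} for all balls, then
\begin{equation}\label{e.surface}
Q_F(\eta)=\iint(\eta(x)-\eta(y))^2\,\nu(x)\cdot\nu(y)\,K(x-y)\,d\sigma(x)\,d\sigma(y)\,.
\end{equation}
\end{lem}

\begin{proof}
Write $D=\eta(x)-\eta(y)$. By a change of variables, $P_s((\mathrm{id}+t\eta e_i)(E),U)$ is the integral of
\[
K(x-y+tDe_i)\,(1+t\partial_i\eta(x))\,(1+t\partial_i\eta(y))
\]
over $(E\times E^c)\setminus(U^c\times U^c)$. For small $t$, the first two $t$-derivatives of this function are bounded by a multiple of $K(x-y)$. The sum over $i$ of the second derivatives at $t=0$ is
\[
D^2\Delta K+2D\,(\nabla\eta(x)+\nabla\eta(y))\cdot\nabla K+2K\,\nabla\eta(x)\cdot\nabla\eta(y)=-\nabla_x\cdot\nabla_y[D^2K]\,.
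\]
This proves the first statement.

For the second, cut off $K$ smoothly near $0$ and near infinity. We obtain kernels $K_\varepsilon\in C_c^\infty(\R^n)$ with $|\nabla^kK_\varepsilon(z)|\le C|z|^{-n-s-k}$ for $k\le2$. For these kernels, \eqref{e.surface} follows from the Gauss--Green formula in each variable. We let $\varepsilon\to0$ by dominated convergence, using Lemma \ref{l.BV} on the left and \eqref{e.growth} on the right.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sheets}]
The statements (L1), (L2), \eqref{e.cover} and \eqref{e.smallarea} hold for $F$ and $\varrho$. In particular, the closed set $S=\{\varrho=0\}$ has dimension at most $n-\beta<n-2$, and so $\R^n\setminus S$ is connected. For $t>0$ we choose a smooth function $\psi_t:\R^n\to[0,1]$ such that
\[
\psi_t=0\ \text{ on }\{\varrho\le t\}\,,\qquad\psi_t=1\ \text{ on }\{\varrho\ge4t\}\,,\qquad|\nabla\psi_t|\le C/t\,.
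\]
Let $M$ be a component of $\partial F\setminus S$. By (L1), it is both open and closed in $\partial F\setminus S$. We may assume that $0\in M$, and we write
\[
\theta(R)=\sup_{r\ge R}r^{1-n}\sigma(M\cap B_r)\,.
\]
The function $\theta$ is positive, bounded and nonincreasing.

\emph{Step 1: $M$ bounds a set.} Near each point of $\R^n\setminus S$, the vector measure $T=-\chi_M\nu\,\sigma$ equals either $D\chi_F$ or zero. Thus $T$ is curl free in $\R^n\setminus S$. By \eqref{e.smallarea}, $\int_{B_R}|\nabla\psi_t|\,d\sigma=O(t^{\beta-2})$ as $t\to0$ for every fixed $R$. Multiplying test functions by $\psi_t$, we conclude that $T$ is curl free in $\R^n$. Hence $T=Dh$ for some $h\in BV_{\rm loc}(\R^n)$.

The function $h-\chi_F$ is constant near each point of $M$. Since $M$ is connected, the constant is the same at all of these points, and we may take it to be zero. Away from $M\cup S$ the function $h$ is locally constant. Therefore $h(1-h)$ is locally constant in $\R^n\setminus S$, and it vanishes near $M$. It follows that $h$ takes only the values $0$ and $1$.

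Let $W$ and $W'$ be the open subsets of $\R^n\setminus(M\cup S)$ on which $h=1$ and $h=0$, respectively. Then
\begin{equation}\label{e.W}
D\chi_W=-\chi_M\nu\,\sigma\,,\qquad\chi_W=\chi_F\ \text{ a.e. in a neighborhood of }M\,.
\end{equation}

\emph{Step 2: a Hardy type inequality.} Let
\[
V_1=K*\chi_{F\setminus W}\,,\qquad V_2=K*\chi_{W\setminus F}\,.
\]
By \eqref{e.W}, $V_1$ is smooth near $W\cup M$ and $V_2$ is smooth near $W'\cup M$. We put $V=V_1$ in $W$ and $V=V_2$ in $W'$. Since
\begin{equation}\label{e.laplace}
\Delta K(z)=(n+s)(2+s)|z|^{-n-s-2}\,,
\end{equation}
we have $\Delta V\ge0$, and the Cauchy--Schwarz inequality gives $|\nabla V|^2\le CV\Delta V$. We claim that, for every $\varphi\in C_c^\infty(\R^n\setminus S)$,
\begin{equation}\label{e.hardy}
\int\varphi^2\Delta V\,dx\le I(\varphi)+C\int|\nabla\varphi|^2V\,dx\,,
\end{equation}
where
\[
I(\varphi)=\iint_{M\times M}(\varphi(x)-\varphi(y))^2K(x-y)\,d\sigma\,d\sigma\,.
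\]

The sets $M\cap\supp\varphi$ and $(\partial F\setminus M)\cap\supp\varphi$ are compact and disjoint. So there is $\eta\in C_c^\infty(\R^n)$ that equals $\varphi$ on $M$ and vanishes on $\partial F\setminus M$. By \eqref{e.surface},
\[
0\le Q_F(\eta)\le I(\varphi)+2\int_M\varphi(x)^2\,\nu(x)\cdot\int_{\partial F\setminus M}K(x-y)\nu(y)\,d\sigma(y)\,d\sigma(x)\,.
\]
The bounded function $f=\chi_F-\chi_W$ vanishes near $M$, and $Df=-\chi_{\partial F\setminus M}\,\nu\,\sigma$. An integration by parts shows that the inner integral equals $-\nabla(V_1-V_2)(x)$ for $x\in M$. The Gauss--Green formula in $W$ and in $W'$ now gives
\[
I(\varphi)\ge2\int_M\varphi^2\,\nu\cdot(\nabla V_1-\nabla V_2)\,d\sigma=2\int_{W\cup W'}\dv(\varphi^2\nabla V)\,dx\,.
\]
This use of the formula is legitimate because $(W\cup M)\cap\supp\varphi$ and $(W'\cup M)\cap\supp\varphi$ are compact. Finally,
\[
2\dv(\varphi^2\nabla V)=2\varphi^2\Delta V+4\varphi\nabla\varphi\cdot\nabla V\ge\varphi^2\Delta V-C|\nabla\varphi|^2V\,,
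\]
and \eqref{e.hardy} follows.

\emph{Step 3: an upper bound.} We show that, for all $R>0$,
\begin{equation}\label{e.upper}
\int_{B_R}\Delta V\,dx\le C\theta(R)R^{n-2-s}\,.
\end{equation}
Observe that $V(x)\le\int|\chi_W(x)-\chi_W(y)|K(x-y)\,dy$. By \eqref{e.W} and Lemma \ref{l.BV},
\begin{equation}\label{e.V}
\int_{B_{2R}}V\,dx\le C\theta(R)R^{n-s}\,,\qquad\int_{B(y,t)}V\,dx\le Ct^{n-s}
\end{equation}
for all $y$ and $t$. Moreover, if $|\zeta|\le1$ and $|\nabla\zeta|\le C/t$, then \eqref{e.growth} yields
\begin{equation}\label{e.I}
I(\zeta)\le Ct^{-1-s}\sigma(M\cap\supp\zeta)\,.
\end{equation}

Fix $\phi\in C_c^\infty(B_{2R})$ with $0\le\phi\le1$, $\phi=1$ on $B_R$ and $|\nabla\phi|\le C/R$. For $t<R/2$ we apply \eqref{e.hardy} to $\varphi=\phi\psi_t=\phi-\zeta_t$, where $\zeta_t=\phi(1-\psi_t)$. By \eqref{e.V} and \eqref{e.I},
\[
I(\phi)+\int|\nabla\phi|^2V\,dx\le C\theta(R)R^{n-2-s}\,.
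\]
By \eqref{e.cover}, the support of $\zeta_t$ is covered by $C(R/t)^{n-\beta}$ balls of radius $4t$. Hence
\[
I(\zeta_t)+\int|\nabla\zeta_t|^2V\,dx\le CR^{n-\beta}t^{\beta-2-s}\,.
\]
This tends to zero with $t$, because $\beta>2+s$. Fatou's lemma gives \eqref{e.upper}.

\emph{Step 4: proof of {\rm(A)}.} Suppose that $\varrho$ is bounded on $M$. By \eqref{e.smallarea}, we have $L^{1-n}\sigma(M\cap B(x,L))\to0$ as $L\to\infty$, uniformly in $x$. By \eqref{e.W} and the relative isoperimetric inequality, we can fix $L$ such that
\[
\min\{|W\cap B(x,L)|,|W'\cap B(x,L)|\}<\tfrac12c_0|B(x,L)|\,,\qquad x\in M\,.
\]
By \eqref{e.density}, the set $F\triangle W$ then fills more than the fraction $c_0/2$ of $B(x,L)$. On the other hand, it has measure zero near $x$. So for each $x\in M$ there is a ball $B^x=B(x,r_x)$, with $r_x<L$, such that
\[
|(F\triangle W)\cap B^x|=\tfrac12c_0|B^x|\,.
\]
Using \eqref{e.density} again, we see that each of $W$ and $W'$ fills at least the fraction $c_0/2$ of $B^x$. Therefore, by \eqref{e.laplace},
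\begin{align*}
C\int_{B^x}\Delta V\,dy&\ge r_x^{-n-s-2}\Bigl(|W\cap B^x|\,|(F\setminus W)\cap B^x|+|W'\cap B^x|\,|(W\setminus F)\cap B^x|\Bigr)\\
&\ge C^{-1}r_x^{n-2-s}\ge C^{-1}L^{-1-s}r_x^{n-1}\,.
\end{align*}

Let $R\ge2L$. We apply the Vitali covering lemma to the balls $B^x$ with $x\in M\cap B_{R/2}$. Together with \eqref{e.growth} and \eqref{e.upper}, this gives
\[
\sigma(M\cap B_{R/2})\le CL^{1+s}\int_{B_R}\Delta V\,dx\le C(L/R)^{1+s}\theta(R)R^{n-1}\,.
\]
The same holds for every radius larger than $R$, and $\theta$ is nonincreasing. Consequently
\[
\theta(R/2)\le C(L/R)^{1+s}\theta(R)\le C(L/R)^{1+s}\theta(R/2)\,.
\]
This is impossible for large $R$, since $0<\theta(R/2)<\infty$.

\emph{Step 5: proof of {\rm(B)}.} We may assume that $\partial F\ne\emptyset$. Let $G$ be a component of $F$. The connected set $\R^n\setminus S$ meets both $G$ and $F^c$, so it contains a point $x\in\partial G\subset\partial F$. Let $M$ be the component of $\partial F\setminus S$ through $x$.

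By (L2), every $y\in M$ lies in the closure of exactly one component of $F$, and this component depends on $y$ in a locally constant way. Hence it is $G$ for all $y\in M$. By (L2) again, $G$ contains a ball of radius $\varrho(y)/4$ for every $y\in M$. Now (B) follows from (A).
\end{proof}

\section{The John condition}\label{s.john}

We treat the set and its boundary at the same time. From now on, $(X,\mu,m,\omega)$ stands for either of the quadruples
\[
(E\cap\Omega,\ \text{Lebesgue measure},\ n,\ d)\qquad\text{or}\qquad(\Sigma,\ \sigma,\ n-1,\ \rho)\,.
\]

\begin{thm}\label{t.john}
There is a constant $c=c(n,s)\ge2$ with the following property. Let $\Omega=B(x_0,10R)$, $E\in\cS(\Omega)$ and $x_0\in\partial E$. Then there are points $z_1,\dots,z_N\in X$, with $N\le c$, such that for every $x\in X\cap B(x_0,R)$ there is a $1$-Lipschitz curve $\gamma:[0,R]\to X\cap\overline B(x_0,3R/2)$ satisfying
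\begin{equation}\label{e.john}
\gamma(0)=x\,,\qquad\gamma(R)\in\{z_1,\dots,z_N\}\,,\qquad\omega(\gamma(t))\ge t/c\quad\text{for }0\le t\le R\,.
\end{equation}
In particular, $E\cap B(x_0,R)$ is covered by at most $c$ John domains with constant $1+2c$, all contained in $E\cap B(x_0,2R)$.
\end{thm}

Here a bounded domain $G$ is a John domain with constant $c$ if each of its points is joined to a fixed center by a curve $\gamma$, parametrized by arc length, with $\dist(\gamma(t),\partial G)\ge t/c$. The theorem follows by iterating the next lemma.

\begin{lem}\label{l.double}
There is $L=L(n,s)\ge1$ with the following property. Let $\Omega$ be a ball that meets $\partial E$, let $E\in\cS(\Omega)$ and $x\in X$, and suppose that $B(x,L\omega(x))\subset\Omega$. Then $x$ is joined to a point $x'$ with $\omega(x')=2\omega(x)$ by a curve in $X$ of length at most $L\omega(x)$, on which $\omega\ge\omega(x)/L$.
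\end{lem}

\begin{proof}
Otherwise, after translation and scaling, there are counterexamples $E_j\in\cS(\Omega_j)$ with $L=j$, $x=0$, $\omega_j(0)=1$ and $\Omega_j\supset B_j$. We may assume that $E_j\to F$ as in Remark \ref{r.compact}, and that the $1$-Lipschitz functions $\min\{\rho_j(y),1+|y|\}$ converge locally uniformly to a function $\varrho$.

Let us verify the assumptions of Theorem \ref{t.sheets}. Since $\beta<n$, the function $1+|y|$ satisfies \eqref{e.scale}. Hence so does $\varrho$, by Proposition \ref{p.scale} and Fatou's lemma. By the Arzel\`a--Ascoli theorem, $F$ coincides with a Lipschitz half-space in $B(y,r)$ if $r<\varrho(y)$.

Fix $\eta\in C_c^\infty(\R^n)$. By \eqref{e.growth} and \eqref{e.translate}, the pairs of points at distance less than $\varepsilon$ contribute $O(\varepsilon^{1-s})$ to $Q_F(\eta)$ and to $Q_{E_j}(\eta)$, uniformly for large $j$. The pairs at distance more than $1/\varepsilon$ contribute $O(\varepsilon^s)$. The rest of the integral converges as $j\to\infty$. Thus $Q_F(\eta)=\lim Q_{E_j}(\eta)\ge0$, by Lemma \ref{l.Q}.

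Suppose first that $\omega=d$. Then $B_1\subset F$. By Theorem \ref{t.sheets}(B), a polygonal curve in $F$ joins $0$ to a point at distance more than $2$ from $\partial F$. Since $d_j\to\dist(\cdot,\partial F)$ locally uniformly, this curve lies in $E_j$ for large $j$, at a distance from $\partial E_j$ that is bounded from below. We stop it at the first point where $d_j=2$ and reach a contradiction.

Suppose next that $\omega=\rho$. Then $0\in\partial F$ and $\varrho(0)=1$. By Theorem \ref{t.sheets}(A) and (L1), a curve in $\partial F\cap\{\varrho>0\}$ joins $0$ to a point where $\varrho>2$. Hence there are $a>0$ and points $y_0=0,y_1,\dots,y_k\in\partial F$ such that
\[
\varrho(y_i)>a\,,\qquad|y_i-y_{i+1}|<a/4\,,\qquad\varrho(y_k)>2\,.
\]
For large $j$ there are points of $\partial E_j$, the first of which is $0$, that satisfy the same inequalities with $\rho_j$ in place of $\varrho$. We join consecutive points by (L1) with $r=a/2$. The resulting curve in $\Sigma_j$ has length at most $ka/2$, and $\rho_j\ge a/2$ on it. We stop it at the first point where $\rho_j=2$ and again reach a contradiction.
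\end{proof}

\begin{proof}[Proof of Theorem \ref{t.john}]
We may assume that $x_0=0$ and $R=1$. Put $r_*=1/(100L)$, and let $\{z_1,\dots,z_N\}$ be a maximal $r_*/4$-separated subset of $\{z\in X\cap B_{5/4}:\omega(z)>r_*\}$. Then $N\le C$.

Let $x\in X\cap B_1$. Starting from $x$, we apply Lemma \ref{l.double} as long as the value of $\omega$ at the current point is at most $r_*$. We parametrize the resulting curve by arc length. Consider a step that starts at a point $y$. The total length up to the end of this step is at most $2L\omega(y)\le1/50$, and $\omega\ge\omega(y)/L$ during the step. So the lemma remains applicable, and $\omega(\gamma(t))\ge t/(2L^2)$.

We arrive at a point $x'\in X\cap B_{5/4}$ with $\omega(x')>r_*$, and $|x'-z_i|<r_*/4$ for some $i$. We continue to $z_i$ along a segment, or along an arc given by (L1). This last piece lies in $B(x',r_*/2)$ and has length at most $r_*/2$. The curve then rests at $z_i$ until time $1$. From $x'$ onwards, $\omega(\gamma(t))\ge r_*/2\ge t/(200L)$. This proves \eqref{e.john}.

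For the last statement, put $\tilde d=\min\{d,1/2\}$. Let $G_i$ be the union of the balls $B(\gamma(t),\tilde d(\gamma(t)))$ over all $t$ and all of the above curves in $E$ that end at $z_i$. The sets $G_i$ lie in $E\cap B_2$ and cover $E\cap B_1$. From a point of $B(\gamma(t_0),\tilde d(\gamma(t_0)))$, go along a segment to $\gamma(t_0)$ and then follow $\gamma$. The John condition is clear on the segment. The length travelled up to $\gamma(t)$ is at most
\[
\tilde d(\gamma(t_0))+t-t_0\le\tilde d(\gamma(t))+2t\le(1+2c)\dist(\gamma(t),\partial G_i)\,.\qedhere
\]
\end{proof}

\section{Sobolev--Poincar\'e and isoperimetric inequalities}\label{s.sobolev}

We keep the assumptions of Theorem \ref{t.john} and write $X'=X\cap B(x_0,2R)$. Let $0<\tau<1$ and $1\le p<\infty$. If $0<\delta<1$ and $u\in L^1_{\rm loc}(X';\mu)$, we put
\[
g_u(y)=\int_{X'\cap B(y,\tau\omega(y))}\frac{|u(y)-u(z)|^p}{|y-z|^{m+\delta p}}\,d\mu(z)\,,\qquad y\in X'\,.
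\]
If $\delta=1$, we assume that $u$ is locally Lipschitz in $X'$ and put $g_u=|\nabla u|^p$, where the gradient is tangential when $X=\Sigma$. In this section and the next, $C$ may also depend on $\delta$, $p$ and $\tau$.

\begin{thm}\label{t.sp}
Let $E\in\cS(B(x_0,10R))$ and $x_0\in\partial E$. There is a partition of $X\cap B(x_0,R)$ into Borel sets $X_1,\dots,X_N$, with $N\le c(n,s)$, that has the following property. If $0<\delta\le1$, $1\le p<m/\delta$ and $q=mp/(m-\delta p)$, then
\begin{equation}\label{e.sp}
\sum_{i=1}^N\int_{X_i}|u-u_{D_i}|^q\,d\mu\le C\biggl(\int_{X'}g_u\,d\mu\biggr)^{q/p}
\end{equation}
for every $u$ as above, where $D_i=X\cap B(z_i,\tau R/(20c))$.
\end{thm}

For $X=\Sigma$ and $\delta=p=1$, this is the counterpart of \eqref{e.BG}. For $X=E\cap\Omega$ and $\delta<1$, it is the counterpart of \eqref{e.improved}. The proof combines a chain of balls with Hedberg's argument \cite{He} and Maz'ya's truncation method, as in \cite{Ha,DIV}.

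\begin{proof}[Proof of Theorem \ref{t.sp}]
We may assume that $x_0=0$ and $R=1$. By the Arzel\`a--Ascoli theorem, the points that are joined to $z_i$ by a curve as in Theorem \ref{t.john} form a relatively closed subset of $X\cap B_1$. We obtain the sets $X_i$ by making these sets disjoint.

Let $x\in X_i$ be a Lebesgue point of $u$, and let $\gamma$ be its curve. For $j\ge0$ and $\lambda\ge1$, put
\[
\kappa=\frac{\tau}{20c}\,,\qquad t_j=(1+\kappa)^{-j}\,,\qquad\lambda A_j=X\cap B(\gamma(t_j),\lambda\kappa t_j)\,.
\]
Then $A_0=D_i$. Since $t_j-t_{j+1}=\kappa t_{j+1}$, we have $A_{j+1}\subset2A_j$. By \eqref{e.john},
\begin{equation}\label{e.where}
4A_j\subset X'\cap B(x,2t_j)\,,\qquad\omega\ge\frac{4t_j}{5c}=\frac{16\kappa t_j}{\tau}\quad\text{on }4A_j\,.
\end{equation}
The measures of $A_j$ and $2A_j$ are comparable to $t_j^m$. Moreover,
\begin{equation}\label{e.local}
t_j^{-2m}\int_{2A_j}\int_{2A_j}|u(y)-u(z)|^p\,d\mu(z)\,d\mu(y)\le Ct_j^{\delta p-m}\int_{4A_j}g_u\,d\mu\,.
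\end{equation}
For $\delta<1$ this follows from \eqref{e.where} and the definition of $g_u$. For $\delta=1$ it is the Poincar\'e inequality in a ball, or on a Lipschitz graph over a disc. Since $u_{A_j}\to u(x)$, we obtain
\begin{equation}\label{e.chain}
|u(x)-u_{D_i}|\le C\sum_{j\ge0}\biggl(t_j^{\delta p-m}\int_{4A_j}g_u\,d\mu\biggr)^{1/p}.
\end{equation}

Write $J(u)=\int_{X'}g_u\,d\mu$, which we may assume to be finite, and
\[
g^*(x)=\sup_{r>0}r^{-m}\int_{X'\cap B(x,r)}g_u\,d\mu\,.
\]
By \eqref{e.where} and \eqref{e.chain},
\[
|u(x)-u_{D_i}|\le C\sum_{j\ge0}\min\bigl\{t_j^\delta g^*(x)^{1/p},\,t_j^{\delta-m/p}J(u)^{1/p}\bigr\}\le Cg^*(x)^{1/q}J(u)^{\delta/m}\,.
\]
We have $\mu(X'\cap B(y,r))\le Cr^m$ for all balls. So the Vitali covering lemma gives $\mu(\{x\in X':g^*(x)>\lambda\})\le CJ(u)/\lambda$. This proves the weak type inequality
\begin{equation}\label{e.weak}
\sup_{\lambda>0}\lambda^q\mu(\{x\in X_i:|u(x)-u_{D_i}|\ge\lambda\})\le CJ(u)^{q/p}\,.
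\end{equation}

Let $v=|u-u_{D_i}|$ and $v_k=\min\{(v-2^k)_+,2^k\}$ for $k\in\Z$. Then $\sum_kv_k=v$ and $\sum_k|v_k(y)-v_k(z)|=|v(y)-v(z)|$. As $p\ge1$, it follows that $\sum_kJ(v_k)\le J(u)$. On the set $\{v\ge2^{k+1}\}$ we have $v_k=2^k$. If $(v_k)_{D_i}\le2^{k-1}$ we apply \eqref{e.weak} to $v_k$, and otherwise we use $\mu(X_i)\le C$. In both cases
\[
2^{kq}\mu(\{x\in X_i:v(x)\ge2^{k+1}\})\le CJ(v_k)^{q/p}+C\bigl((v_k)_{D_i}\bigr)^q\,.
\]
Summing over $k$ and using $q\ge p\ge1$, we get
\[
\int_{X_i}v^q\,d\mu\le CJ(u)^{q/p}+C(v_{D_i})^q\,.
\]
Finally, $v_{D_i}\le CJ(u)^{1/p}$ by \eqref{e.local} with $j=0$.
\end{proof}

\begin{cor}\label{c.iso}
There are $C,\varepsilon>0$, depending only on $n$ and $s$, such that the following holds. Let $A\subset\Sigma$ be a relatively open set of finite measure whose boundary $\partial A$ relative to $\Sigma$ is smooth. Then
\[
\cH^{n-1}(A)^{\frac{n-2}{n-1}}\le C\,\cH^{n-2}(\partial A)
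\]
in each of the following cases:
\begin{itemize}
\item[(A)] $E\in\cS(\R^n)$;
\item[(B)] $E\in\cS(B(x_0,10R))$, $x_0\in\partial E$ and $A\subset B(x_0,\varepsilon R)$.
\end{itemize}
\end{cor}

\begin{proof}
Since $\mu(D_i)\ge R^m/C$ and $\mu(X_i)\le CR^m$, inequality \eqref{e.sp} gives
\begin{equation}\label{e.sobolev}
\|u\|_{L^q(X\cap B(x_0,R))}\le C\biggl(\int_{X'}g_u\,d\mu\biggr)^{1/p}+CR^{\frac mq-m}\int_{X'}|u|\,d\mu\,.
\end{equation}
We take $X=\Sigma$ and $\delta=p=1$, and approximate $\chi_A$ by smooth functions strictly in $BV(\Sigma)$. This yields
\[
\sigma(A\cap B(x_0,R))^{\frac{n-2}{n-1}}\le C\,\cH^{n-2}(\partial A)+CR^{-1}\sigma(A)\,.
\]
In case (A) we let $R\to\infty$. In case (B) we have $\sigma(A)^{1/(n-1)}\le C\varepsilon R$ by \eqref{e.growth}, so the last term can be absorbed if $\varepsilon$ is small.
\end{proof}

\begin{rem}
Let $E\in\cS(\R^n)$ and let $u$ be integrable on $X$. Letting $R\to\infty$ in \eqref{e.sobolev}, we obtain a global Sobolev inequality without a lower order term. For $X=\Sigma$ and $\delta<1$, it strengthens the inequality of \cite[Theorem 1.5]{CC} for such sets. Indeed, only the pairs with $|y-z|<\tau\rho(y)$ appear on the right hand side, and no interaction between different sheets is used.
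\end{rem}

\section{Comparability of the seminorms}\label{s.compare}

In a bounded Lipschitz domain $G$, the full fractional seminorm is bounded by a constant times the truncated seminorm in \eqref{e.improved}, for every $\tau\in(0,1]$; see \cite[formula (13)]{Dy}. The next theorem extends this to nonlocal minimal sets, together with a Hardy inequality for the regularity scale. On $\Sigma$, the case $p=2$ and $\delta=(1+s)/2$ is the seminorm that occurs in the second variation.

\begin{thm}\label{t.compare}
Let $E\in\cS(B(x_0,10R))$, $x_0\in\partial E$ and $Y=X\cap B(x_0,R)$. Let $0<\delta,\tau<1$ and $p\ge1$. Assume that $\delta p\le2+s$ if $m=n$, and that $\delta p\le1+s$ if $m=n-1$. Then
\begin{multline*}
\int_Y\frac{|u|^p}{\rho^{\delta p}}\,d\mu+\int_Y\int_Y\frac{|u(x)-u(y)|^p}{|x-y|^{m+\delta p}}\,d\mu(y)\,d\mu(x)\\
\le C\int_{X'}g_u\,d\mu+\frac{C}{R^{\delta p}}\int_{X'}|u|^p\,d\mu
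\end{multline*}
for every $u\in L^p(X';\mu)$.
\end{thm}

\begin{proof}[Proof of the estimate for the first term]
Let $x_0=0$ and $R=1$. Then $\omega\le\rho\le10$ on $X'$. Choose $\varepsilon\in(0,\delta p)$ such that $\delta p+\varepsilon<\beta-(n-m)$. By \eqref{e.scale} or \eqref{e.smallarea},
\begin{equation}\label{e.moments}
\int_{X'\cap B(y,r)}\rho^{-b}\,d\mu\le Cr^{m-b}\,,\qquad y\in B_2\,,\quad r\le2\,,\quad0\le b\le\delta p+\varepsilon\,.
\end{equation}
In particular, $|u_{D_i}|^p\int_Y\rho^{-\delta p}\,d\mu\le C\int_{X'}|u|^p\,d\mu$. It therefore suffices to estimate $u-u_{D_i}$ on $X_i$.

We apply H\"older's inequality to \eqref{e.chain} with the weights $\max\{t_j/\rho(x),\rho(x)/t_j\}^\varepsilon$. Writing $H(\lambda)=\lambda^{\delta p+\varepsilon}+\lambda^{\delta p-\varepsilon}$ and using \eqref{e.where}, we obtain
\[
\frac{|u(x)-u_{D_i}|^p}{\rho(x)^{\delta p}}\le C\sum_{j\ge0}H\Bigl(\frac{t_j}{\rho(x)}\Bigr)t_j^{-m}\int_{X'\cap B(x,2t_j)\cap\{\rho\ge t_j/(2c)\}}g_u\,d\mu\,.
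\]
By Fubini's theorem, the integral of the right hand side over $X_i$ is at most
\[
C\int_{X'}g_u(y)\sum_{j\,:\,t_j\le2c\rho(y)}t_j^{-m}\int_{X'\cap B(y,2t_j)}H\Bigl(\frac{t_j}{\rho(x)}\Bigr)\,d\mu(x)\,d\mu(y)\,.
\]
By \eqref{e.moments}, each term of the sum is at most $C$, and only a bounded number of terms have $t_j>\rho(y)/4$. If $t_j\le\rho(y)/4$, then $\rho\ge\rho(y)/2$ on $B(y,2t_j)$, and the term is at most $C(t_j/\rho(y))^{\delta p-\varepsilon}$. Hence the sum is bounded.
\end{proof}

\begin{proof}[Proof of the estimate for the second term]
Put $a=\tau/1000$. If $|x-y|\ge a\rho(x)$, then also $|x-y|\ge a\rho(y)/2$. By the upper bound for the measure of balls, such pairs contribute at most $C\int_Y|u|^p\rho^{-\delta p}\,d\mu$, which has already been estimated. If $X=\Sigma$, the remaining pairs occur in $g_u$, and the proof is complete.

Let $X=E\cap\Omega$. We cover $Y$ by balls $B^k=B(w_k,r_k)$, with $w_k\in Y$ and $r_k=a\rho(w_k)$, such that the balls $\frac15B^k$ are disjoint. Since $\rho$ is $1$-Lipschitz, the balls $25B^k\subset B_2$ have bounded overlap. If $x\in B^k$ and $|x-y|<a\rho(x)$, then $y\in3B^k$.

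If $3B^k\subset E$, let $G_k=3B^k$. Otherwise we use graph coordinates centered at a point of $\partial E\cap3B^k$, and let
\[
G_k=\{|y'|<6r_k\,,\ h(y')-12r_k<y_n<h(y')\}\,.
\]
In both cases $E\cap3B^k\subset G_k\subset E\cap25B^k$. Up to a similarity, $G_k$ is the unit ball or a $2$-bi-Lipschitz image of a fixed cylinder. We apply \cite[formula (13)]{Dy} in these two fixed domains with the parameter $\tau/4$. Since $\dist(\cdot,\partial G_k)\le d$ in $G_k$, this gives
\[
\int_{G_k}\int_{G_k}\frac{|u(x)-u(y)|^p}{|x-y|^{n+\delta p}}\,dy\,dx\le C\int_{G_k}g_u\,dx\,.
\]
Summing over $k$ finishes the proof.
\end{proof}

\end{document}
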